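# THE OPPENHEIM CONJECTURE FOR CUBIC FORMS IN MANY VARIABLES

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
§1 Preliminaries
§2 The invariant $g(C)$
§3 The circle method
§4 Pencils of quadratic polynomials
§5 Rational subspaces
§6 The Oppenheim conjecture for cubic forms

## Introduction

In this paper $C$ is a cubic form in $n$ variables with real coefficients, and we study its values at integer points. A form is called *irrational* if it is not a real multiple of a form with rational coefficients. The *rank* of $C$ is the least number of real linear forms in which $C$ can be written as a polynomial. So the rank is $n$ unless the projective hypersurface $C=0$ is a cone.

For quadratic forms, the distribution of values was the subject of the Oppenheim conjecture. Margulis [12] proved the conjecture, and Dani and Margulis [5] refined it as follows.

**Theorem (0.1) (Margulis, Dani–Margulis)** *The values at primitive integer points of an irrational, non-degenerate, indefinite quadratic form in at least three variables are dense in $\mathbb R$.*

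Yukie asked for analogues in higher degree. In [23] he used Ratner's theorem to find a family of cubic forms in five variables with dense values, namely the sufficiently irrational real transforms of the cubic invariant of binary quartics. That method needs a large stabilizer, and a general cubic form has a finite one.

The circle method needs no symmetry, but it has given density only under hypotheses on the shape of the form. The method of Davenport and Heilbronn [8] treats diagonal forms. Rydin Myerson [16] treated inequalities under non-singularity hypotheses, after the work of Bentkus–Götze [1] and Müller [13] on quadratic forms.

For arbitrary cubic forms, the known results concern only the solubility of $|C(x)|<\epsilon$ in non-zero integer vectors. Pitman [14] proved this for very large $n$, and Schmidt [19] extended it to all odd degrees. Freeman [9] showed that $n\ge 359\,551\,882$ suffices. The best bound known to us is $n\ge 358\,823\,708$, due to Chow [4]. These results allow $C(x)=0$, so they say nothing about density.

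Our main result is the cubic analogue of Theorem (0.1) in large rank. It has no hypothesis on the stabilizer, on the singularities, or on the Diophantine type of the coefficients.

**Theorem (0.2)** *Let $C$ be a real cubic form of rank at least $47$ which is irreducible over $\mathbb R$. If $C$ is irrational, its values at primitive integer points are dense in $\mathbb R$.*

Part of the proof also gives the following bound for small values.

**Theorem (0.3)** *Let $C$ be any real cubic form in $n\ge 37$ variables. Then for every $\epsilon>0$ there is $x\in\mathbb Z^n\setminus\{0\}$ with $|C(x)|<\epsilon$.*

Irrationality is clearly necessary in Theorem (0.2). Irreducibility cannot be dropped either. The form
$$(x_1-\sqrt2\,x_2)(x_1^2+\cdots+x_n^2)$$
is irrational and has rank $n$, but its non-zero values at integer points are at least $1/\sqrt3$ in absolute value.

We do not expect the numbers 47 and 37 to be optimal, and Theorem (0.2) does not cover the forms of rank five in [23]. For rational forms, Theorem (0.3) holds for $n\ge16$ by Davenport [6] and fails for $n=9$. The recent preprint of Bonolis, Browning, Glas and Wang [3] obtains $n\ge10$ in that case.

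The proof is divided by an invariant $g(C)$, the least total codimension of a pair of subspaces of the kind found by Davenport [6]. If $g(C)\ge25$, we use the circle method. This part follows [1], [13], [17], [18], and we claim no novelty for non-singular forms.

The main point is the case $g(C)\le24$. Here $C$ vanishes on a large real subspace, about whose arithmetic nothing is known. We show that if the values of $C$ miss an interval, then $C$ also vanishes on a *rational* subspace of dimension 11. On the translates of this subspace $C$ is a quadratic polynomial, and these polynomials together force $C$ to be a multiple of a rational form. Such fibrations were used for rational cubic equations by Watson [22] and by Kumaraswamy–Rome [11].

In §1, we collect some lemmas and the classical theorems we use. In §2, we define $g(C)$ and prove its two basic properties. In §3, we apply the circle method to cubic forms with $g(C)\ge 25$ and to quadratic polynomials in nine variables. In §4, we prove density for cubic forms which contain a suitable rational subspace of codimension two. In §5, we construct the rational subspaces. In §6, we prove Theorems (0.2) and (0.3).

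## §1 Preliminaries

We put $e(t)=e^{2\pi it}$. For $x\in\mathbb R^n$, $|x|$ is the supremum norm and $\|x\|$ is the distance to $\mathbb Z^n$. A subspace of $\mathbb R^n$ is *rational* if it is spanned by integer vectors. To a form $F$ of degree $d$ we attach the symmetric multilinear form
$$\Gamma(x_1,\dots,x_d)=\partial_{x_1}\cdots\partial_{x_d}F,$$
and we regard $\Gamma(x_1,\dots,x_{d-1},\cdot)$ as a vector in $\mathbb R^n$. The rank of a cubic form $C$ is the codimension of its *vertex* $\{v\mid \partial_vC=0\}$.

If $h\ge2$, the primitive vectors in a non-empty open cone of $\mathbb R^h$ have positive density. In particular they are Zariski dense.

**Lemma (1.1)** *Let $P$ be a non-zero vector of polynomials in $\mathbb R[y]$, where $y=(y_1,\dots,y_h)$. Suppose $P(y)$ is a real multiple of a rational vector for a Zariski dense set of $y\in\mathbb Q^h$. Then $P=\lambda G$, where $\lambda\in\mathbb R[y]$ and $G$ is a vector of polynomials in $\mathbb Z[y]$.*

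*Proof.* Write $P=\sum\theta_iP_i$, where the $\theta_i\in\mathbb R$ are linearly independent over $\mathbb Q$ and the $P_i\neq0$ have rational coefficients. If $y$ is rational, a rational linear form which kills $P(y)$ kills every $P_i(y)$. So the $P_i(y)$ are proportional on a Zariski dense set, and the $P_i$ are proportional over $\mathbb Q(y)$. Divide $P_1$ by the greatest common divisor of its entries and clear denominators to obtain $G$. Then every $P_i$ is a polynomial multiple of $G$. $\square$

**Lemma (1.2)** *If $C$ is irrational, the pairs $(x,x')\in\mathbb Z^n\times\mathbb Z^n$ for which $C(x),C(x')$ are linearly dependent over $\mathbb Q$ are not Zariski dense.*

*Proof.* Otherwise $(C(x),C(x'))=\lambda G$ as in Lemma (1.1). Since $\lambda$ divides both $C(x)$ and $C(x')$, it is constant. Then $C$ is not irrational. $\square$

**Lemma (1.3)** *If $C$ is irreducible over $\mathbb R$ and $\partial_vC$ is not the zero polynomial, there is $x\in\mathbb R^n$ with $C(x)=0$ and $\partial_vC(x)\ne0$.*

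*Proof.* An irreducible real polynomial which changes sign divides every polynomial vanishing on its real zeros [2, Theorem 4.5.1]. The form $C$ changes sign and does not divide $\partial_vC$. $\square$

We use four known theorems. The first is [7, Lemma 12.6].

**Theorem (1.4) (Davenport)** *Let $L$ be a real symmetric $n\times n$ matrix and $a>1$. Let $U(Z)$ be the number of $x\in\mathbb Z^n$ with $|x|<aZ$ and $\|Lx\|<Z/a$. Then $U(Z_2)\ll_n(Z_2/Z_1)^nU(Z_1)$ for $0<Z_1\le Z_2\le1$.*

For the next form of Weyl's inequality, see [10, Proposition 4.3].

**Theorem (1.5) (Weyl)** *Given $d$ and $\delta>0$, there is $A$ with the following property. If $f(t)=\sum_{i=0}^da_it^i$ is real and $|\sum_{t=1}^Ne(f(t))|\ge\delta N$, there is an integer $1\le q\le A$ with $\|qa_i\|\le AN^{-i}$ for $1\le i\le d$.*

**Theorem (1.6) (Weyl, Vinogradov)** *Let $f$ be a real polynomial in one variable such that $f-f(0)$ has an irrational coefficient. Then $f(t)$ is uniformly distributed modulo $1$ as $t$ runs through the positive integers, and also as $t$ runs through the primes in a reduced residue class.*

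For the statement on primes, see [15]. A residue class modulo $M$ is detected by adding terms $at/M$ to the integer multiples of $f$.

The last theorem is the local-global principle for quadratic equations; see [20], [21].

**Theorem (1.7) (Tartakowsky, Watson)** *Let $f\in\mathbb Z[z_1,\dots,z_k]$, $k\ge5$, be a quadratic polynomial with non-degenerate quadratic part $Q$. Suppose $f$ has a zero in $\mathbb Z_p^k$ for every prime $p$. If $Q$ is indefinite, $f$ has a zero in $\mathbb Z^k$. If $Q$ is positive definite, the same holds provided $\min_{\mathbb R^k}f\le -R(Q)$, where $R(Q)$ depends only on $Q$.*

## §2 The invariant $g(C)$

Let $\Gamma$ be the trilinear form of $C$.

**Definition (2.1)** *$g(C)$ is the minimum of $\operatorname{codim}T+\operatorname{codim}K$ over all pairs of subspaces $T,K\subset\mathbb R^n$ with $\Gamma(T,K,K)=0$.*

We write $g=g(C)$. The pair $T=0$, $K=\mathbb R^n$ shows that $g\le n$.

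The next proposition is useful when $g$ is large. Rydin Myerson [18] proved it with the codimension of the singular locus in place of $g$, and his argument also passes through pairs $(T,K)$. We give a short proof of the version we need.

**Proposition (2.2)** *For $B\ge1$, the number of $x,y\in\mathbb Z^n$ with $|x|,|y|\le B$ and $|\Gamma(x,y,\cdot)|\le B$ is $O_{C,\epsilon}(B^{2n-g+\epsilon})$.*

*Proof.* In this proof norms are Euclidean. Let $H(x)$ be the symmetric matrix of $\Gamma(x,\cdot,\cdot)$, multiplied by a positive constant so that its operator norm is at most $|x|$. Put
$$\nu(\delta)=\operatorname{vol}\{(x,y)\mid |x|,|y|\le1,\ |H(x)y|\le\delta\}.$$
Moving a pair counted in the proposition by a bounded amount changes $H(x)y$ by $O(B)$. Surrounding these pairs by unit cubes and rescaling, we see that their number is $\ll B^{2n}\nu(O(1/B))$. So it suffices to prove $\nu(\delta)\ll\delta^{g-\epsilon}$.

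Let $0<\theta<1/2$ and let $J$ be a positive integer. The implied constants and the constant $A$ below do not depend on $\theta$ or $J$. For $|x|\le1$ and $0\le j\le J$, let $r_j(x)$ be the number of eigenvalues of $H(x)$ of absolute value greater than $\theta^j$. This sequence is non-decreasing, so there are at most $(J+1)^n$ possibilities for it. Fix one, $(r_j)$, and let $X$ be the set of $x$ which have this sequence. Diagonalizing $H(x)$, we get
$$\operatorname{vol}\{y\mid |y|\le1,\ |H(x)y|\le\theta^J\}\le2^n\theta^{r_0+\cdots+r_{J-1}}\qquad(x\in X).\tag{2.3}$$

Call an index $0\le j<J$ *good* if $j\ge1$ and $r_{j-1}=r_{j+1}$. All but at most $2n+1$ indices are good. We claim that for good $j$, the part of $X$ in a ball of radius $\theta^j$ can be covered by at most $A\theta^{g-r_j-n}$ balls of radius $\theta^{j+1}$. Put $r=r_j$. The claim is trivial if $r\ge g$, so assume $r<g$.

Let $x,x'\in X$ with $|x-x'|\le2\theta^j$. Each eigenvalue of $H(x)$ or $H(x')$ has absolute value either greater than $\theta^{j-1}$ or at most $\theta^{j+1}$. Let $K,K'$ be the spans of the eigenvectors of the second kind for $H(x),H(x')$ respectively. Both have codimension $r$.

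Let $v\in K$ be a unit vector, and write $v=v'+v''$ with $v'\in K'$ and $v''\perp K'$. Since $|H(x')v|\le3\theta^j$, we have $|v''|\le3\theta$. Hence
$$|{}^tvH(x')v|=|{}^tv'H(x')v'+{}^tv''H(x')v|\le10\,\theta^{j+1}.$$
Also $|{}^tvH(x)v|\le\theta^{j+1}$. Let $\Phi_K$ be the linear map which sends $u\in\mathbb R^n$ to the restriction of the bilinear form $H(u)$ to $K\times K$. We have shown that $\Phi_K(x'-x)=O(\theta^{j+1})$.

The kernel $T$ of $\Phi_K$ satisfies $\Gamma(T,K,K)=0$. So $\Phi_K$ has rank at least $g-r$, and this holds for every subspace $K$ of codimension $r$. The Grassmannian is compact, so the $(g-r)$-th largest singular value of $\Phi_K$ has a positive lower bound independent of $K$. Therefore $x'-x$ lies within $O(\theta^{j+1})$ of a subspace of codimension $g-r$ which depends only on $x$. This proves the claim.

For the other indices we use the trivial bound $A\theta^{-n}\le A\theta^{-n}\theta^{g-r_j-n}$. Multiplying these covering numbers, we get
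$$\operatorname{vol}X\ll A^J\theta^{-n(2n+1)}\prod_{j<J}\theta^{g-r_j}.$$
With (2.3), this gives $\nu(\theta^J)\ll(J+1)^nA^J\theta^{-n(2n+1)}\theta^{gJ}$. Now fix $\theta$ so small that $2^nA\le\theta^{-\epsilon}$. Since $\nu$ is monotone, the proposition follows. $\square$

The next proposition is useful when $g$ is small. Its proof shows that $C$ is unstable in the sense of invariant theory if $3g<2n$. A closely related inequality, for rational cubic forms without rational zeros, is proved in [3] and is connected there with the Hilbert–Mumford criterion.

**Proposition (2.4)** *Let $k$ be a positive integer with $2(k-1)<2n-3g$. For every $\epsilon>0$ there is a symmetric convex body on which $|C|\le\epsilon$ and which contains $k$ linearly independent integer vectors.*

*Proof.* Let $(T,K)$ attain the minimum in (2.1). Write $\mathbb R^n=V_1\oplus V_2\oplus V_3\oplus V_4$ with
$$V_1=T\cap K,\qquad V_1\oplus V_2=K,\qquad V_1\oplus V_3=T.$$
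If $n_i=\dim V_i$, then $g=n_2+n_3+2n_4$. For $\tau\ge1$, let $a_\tau$ act on $V_1,\dots,V_4$ by $\tau^2,1,\tau^{-1},\tau^{-4}$.

The triples of exponents with positive sum are
$$(2,2,2),\quad(2,2,0),\quad(2,0,0),\quad(-1,2,2),\quad(-1,2,0).$$
In each of them the first space lies in $T$ and the other two lie in $K$. So the corresponding components of $\Gamma$ vanish, and the coefficients of $C(a_\tau x)$ are bounded for $\tau\ge1$. Choose a ball $\mathcal B$ about the origin so small that $|C|\le\epsilon$ on $a_\tau\mathcal B$ for all $\tau\ge1$.

We have $\det a_\tau=\tau^{2n-2n_2-3n_3-6n_4}\ge\tau^{2n-3g}$. By Minkowski's second theorem, the successive minima of $a_\tau\mathcal B$ with respect to $\mathbb Z^n$ satisfy $\lambda_1\cdots\lambda_n\ll\tau^{3g-2n}$. The body has diameter $O(\tau^2)$, so $\lambda_1\gg\tau^{-2}$. If $\lambda_k>1$, then $\lambda_1\cdots\lambda_n\gg\tau^{-2(k-1)}$, which is impossible for large $\tau$. $\square$

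## §3 The circle method

In this section $F$ is a real form of degree $d$ in $n$ variables, of one of two kinds:

- $d=2$, $n=9$ and $F$ is non-degenerate;
- $d=3$ and $g(F)\ge25$.

Put $\kappa=9/4$ in the first case and $\kappa=49/16$ in the second. Then $\kappa>d$, and for $B\ge1$,
$$\#\{x_1,\dots,x_{d-1}\in\mathbb Z^n\mid |x_i|\le B,\ |\Gamma(x_1,\dots,x_{d-1},\cdot)|\le B^{d-2}\}\ll B^{(d-1)n-2^d\kappa}.\tag{3.1}$$
For $d=2$ the left side is bounded. For $d=3$ this follows from Proposition (2.2).

Let $w\ge0$ be a smooth function with compact support in $(-\frac14,\frac14)^n$. For $P\ge2$ and $\xi\in\mathbb R^n$, put
$$S(\alpha)=P^{-n}\sum_{x\in\mathbb Z^n+\xi}w(x/P)\,e(\alpha F(x)).$$
In the next two lemmas the implied constants depend only on $F$ and $w$. The idea of bounding $S(\alpha)S(\alpha+\beta)$ is due to Bentkus and Götze [1], and to Rydin Myerson [17] in higher degree. It is important here that no factor $P^\epsilon$ or $\log P$ is lost.

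**Lemma (3.2)** *For $\beta\ne0$ put $B(\beta)=\min(|\beta|^{-1/(d-1)},P^d|\beta|)$. Then for all real $\alpha$,*
$$|S(\beta)|+|S(\alpha)S(\alpha+\beta)|\ll B(\beta)^{-2\kappa}.$$

*Proof.* Consider a sum
$$S'=P^{-n}\sum_{x\in\mathbb Z^n+\xi}w_1(x/P)\,e(\beta F(x)+f(x)),$$
where $f$ is a real polynomial of degree less than $d$, and $w_1$ is either $w$ or the product of $w$ with a translate of $w$. The sum $S(\beta)$ is of this type. Writing the second variable of summation as $x+u$, we see that $S(\alpha+\beta)\overline{S(\alpha)}$ is $P^{-n}$ times a sum of $O(P^n)$ such sums. So it suffices to bound $S'$.

We apply Weyl differencing $d-1$ times. The innermost sum then has the linear phase $\beta\Gamma(x_1,\dots,x_{d-1},x)$, up to a constant, and a smooth weight whose derivatives are bounded in terms of $w$. By Poisson summation,
$$|S'|^{2^{d-1}}\ll P^{-(d-1)n}\sum_{|x_1|,\dots,|x_{d-1}|<P/2}\bigl(1+P\|\beta\Gamma(x_1,\dots,x_{d-1},\cdot)\|\bigr)^{-n-1}.$$

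For $1\le B\le P$, let $M(B)$ be the number of integer tuples with
$$|x_i|<B,\qquad\|\beta\Gamma(x_1,\dots,x_{d-1},\cdot)\|<B^{d-1}P^{-d}.$$
Fix $x_1,\dots,x_{d-2}$ and divide $\mathbb R^n/\mathbb Z^n$ into half-open cubes of side $1/\lceil P\rceil$. If two values of $x_{d-1}$ put $\beta\Gamma(x_1,\dots,x_{d-1},\cdot)$ in the same cube, their difference completes a tuple counted by $M(P)$. Summing over the cubes, we get $|S'|^{2^{d-1}}\ll P^{-(d-1)n}M(P)$. We now apply Theorem (1.4) to each $x_i$ in turn, with $Z_1/Z_2=B/P$. This gives
$$|S'|^{2^{d-1}}\ll B^{-(d-1)n}M(B).$$

Take $B=cB(\beta)$ with a small constant $c>0$. Then $B\le P$, because $B(\beta)^d\le P^d$. If $B<1$ the lemma is trivial. Otherwise a tuple counted by $M(B)$ satisfies $|\beta\Gamma(x_1,\dots,x_{d-1},\cdot)|<\frac12$, and hence
$$|\Gamma(x_1,\dots,x_{d-1},\cdot)|<\frac{B^{d-1}}{P^d|\beta|}\le B^{d-2}.$$
So (3.1) gives $S'\ll B^{-2\kappa}$. $\square$

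**Lemma (3.3)** *For any interval $J$ of length one and any $\delta>0$,*
$$\int_{\alpha\in J,\ |S(\alpha)|\le\delta}|S(\alpha)|\,d\alpha\ll\delta^{1-d/\kappa}P^{-d}.$$
*In particular, $\int_J|S(\alpha)|\,d\alpha\ll P^{-d}$.*

*Proof.* Let $0<\sigma\le\sup|S|\ll1$. By Lemma (3.2), the distance between two points at which $|S|\ge\sigma$ is either $\gg\sigma^{(d-1)/\kappa}$ or $\ll\sigma^{-1/\kappa}P^{-d}$. So the set of such points in $J$ has measure $O(\sigma^{-d/\kappa}P^{-d})$. Now sum over dyadic values of $\sigma$ and use $\kappa>d$. $\square$

We now take sequences $P_j\to\infty$ and $\xi_j\to\xi$, and write $S_j$ for the corresponding sums. Consider the condition
$$F\text{ is irrational, or else }d=2\text{ and }\xi\notin\mathbb Q^n.\tag{3.4}$$

**Lemma (3.5)** *If (3.4) holds, $S_j\to0$ uniformly on compact subsets of $\mathbb R\setminus\{0\}$.*

*Proof.* Otherwise, along a subsequence, $|S_j(\alpha_j)|\gg1$ and $\alpha_j\to\alpha\ne0$. Fix $v\in\mathbb Z^n$ with $F(v)\ne0$; constants may now depend on $v$. The sum $S_j$ splits into $O(P_j^{n-1})$ sums over progressions with difference $v$. By partial summation, there are $x_j\in\mathbb Z^n+\xi_j$ with $|x_j|\ll P_j$ and integers $N_j\asymp P_j$ such that
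$$\Bigl|\sum_{t=1}^{N_j}e(\alpha_jF(x_j+tv))\Bigr|\gg N_j.$$
Apply Theorem (1.5) and pass to a subsequence on which $q$ is constant. Then $\|q\alpha_jF(v)\|\ll P_j^{-d}$. Hence $q\alpha F(v)\in\mathbb Z$ and $\alpha_j-\alpha\ll P_j^{-d}$. Since $v$ was arbitrary, $\alpha F$ has rational coefficients.

Let $d=2$. The coefficient of $t$ in the phase is $\alpha_j\Gamma(x_j,v)=\alpha\Gamma(x_j,v)+O(P_j^{-1})$. So $\|q\alpha\Gamma(x_j,v)\|\to0$. The numbers $\alpha\Gamma(x_j-\xi_j,v)$ are rational with a common denominator. It follows that $\alpha\Gamma(\xi,v)\in\mathbb Q$. The admissible $v$ span $\mathbb Q^n$, and $\alpha\Gamma$ is rational and non-degenerate. So $\xi\in\mathbb Q^n$. In either degree we have contradicted (3.4). $\square$

Assume from now on that $\nabla F\ne0$ on the support of $w$. Then the image of the measure $w(x)dx$ under $F$ has a smooth compactly supported density $\rho$, and $\rho(F(x_0))>0$ whenever $w(x_0)>0$. Let $R_j$ be real numbers with $R_j/P_j^d\to r_0$. For $\phi\in C_c^\infty(\mathbb R)$ put
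$$\mu_j(\phi)=P_j^{d-n}\sum_{x\in\mathbb Z^n+\xi_j}w(x/P_j)\,\phi(F(x)-R_j).$$

**Proposition (3.6)** (1) *$\mu_j(\phi)$ is bounded in terms of $F,w,\phi$ only.*

(2) *If (3.4) holds, then $\mu_j(\phi)\to\rho(r_0)\int\phi$.*

(3) *Put $\phi_A(u)=A^{-1}\phi(u/A)$. Whether or not (3.4) holds,*
$$\lim_{A\to\infty}\limsup_{j\to\infty}\Bigl|\mu_j(\phi_A)-\rho(r_0)\int\phi\Bigr|=0.$$

*Proof.* By Fourier inversion,
$$\mu_j(\phi)=P_j^d\int_{\mathbb R}\hat\phi(\alpha)S_j(\alpha)e(-\alpha R_j)\,d\alpha.$$
So (1) follows from Lemma (3.3) and the decay of $\hat\phi$. Let $U$ be large, and divide the integral into three ranges.

In the range $|\alpha|\le UP_j^{-d}$, put $\alpha=\gamma P_j^{-d}$. Then $S_j(\alpha)$ is a Riemann sum which tends uniformly to $\int\rho(u)e(\gamma u)\,du$. So, letting $j\to\infty$ and then $U\to\infty$, the contribution of this range tends to $\hat\phi(0)\rho(r_0)$.

In the range $UP_j^{-d}<|\alpha|\le U^{1-d}$, Lemma (3.2) gives $S_j(\alpha)\ll U^{-2\kappa}$. By Lemma (3.3), the contribution is $O(U^{-2(\kappa-d)}\sup|\hat\phi|)$.

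If (3.4) holds, the contribution of the range $|\alpha|>U^{1-d}$ tends to $0$ as $j\to\infty$, by Lemmas (3.3), (3.5) and the decay of $\hat\phi$. This proves (2).

For (3), note that $\hat\phi_A(\alpha)=\hat\phi(A\alpha)$. The limit as $j\to\infty$ in the first range, and the bound in the second, do not depend on $A$. The third range contributes $O_{U,\phi}(A^{-2})$ by Lemma (3.3). $\square$

**Corollary (3.7)** *Let $Q$ be a non-degenerate quadratic form in nine variables, and let $\xi_j\in\mathbb R^9$, $R_j\in\mathbb R$. Assume that $Q$ is indefinite, or that $Q$ is positive definite and $R_j\to+\infty$. Let $\delta_j$ be the distance from $R_j$ to $Q(\mathbb Z^9+\xi_j)$.*

(1) *The sequence $\delta_j$ is bounded.*

(2) *Suppose $\xi_j\to\xi$ modulo $\mathbb Z^9$. If $Q$ is irrational or $\xi\notin\mathbb Q^9$, then $\delta_j\to0$.*

*Proof.* Choose $x_0\ne0$ in $(-\frac14,\frac14)^9$, with $Q(x_0)=0$ if $Q$ is indefinite. Put $r_0=Q(x_0)$, and take $w$ supported near $x_0$ with $w(x_0)>0$. Take $P_j=(R_j/r_0)^{1/2}$ in the definite case and $P_j=j+1+|R_j|$ in the indefinite case. Then (2) follows from Proposition (3.6)(2).

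If (1) fails, pass to a subsequence on which $\delta_j\to\infty$ and $\xi_j$ converges modulo $\mathbb Z^9$. For each $A$ we then have $\mu_j(\phi_A)=0$ for large $j$. This contradicts Proposition (3.6)(3). $\square$

**Corollary (3.8)** *If $C$ is an irrational cubic form with $g(C)\ge25$, its values at primitive integer points are dense in $\mathbb R$.*

*Proof.* A reducible cubic form vanishes on a hyperplane and so has $g\le2$. Thus $C$ is irreducible, and it has a non-singular real zero by Lemma (1.3). After scaling this zero, we can choose $w$ with $\rho(0)>0$.

Let $\phi\ge0$ be a non-zero smooth function supported in a given bounded interval. With $\mu(m)$ the Möbius function,
$$P^{3-n}\sum_{x\text{ primitive}}w(x/P)\phi(C(x))=\sum_{m\ge1}\mu(m)\,P^{3-n}\sum_{x\in\mathbb Z^n}w(mx/P)\phi(m^3C(x)).$$
By Proposition (3.6)(2), the $m$-th term tends to $\mu(m)m^{-n}\rho(0)\int\phi$ as $P\to\infty$. It vanishes if $P/m<2$. The functions $\phi(m^3u)$ have a common majorant in $C_c^\infty(\mathbb R)$, so the $m$-th term is $O(m^{3-n})$ by Proposition (3.6)(1). Hence the sum tends to $\zeta(n)^{-1}\rho(0)\int\phi>0$. $\square$

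## §4 Pencils of quadratic polynomials

In this section $y=(s,t)\in\mathbb R^2$ and $z\in\mathbb R^k$, and $C$ is a cubic form which vanishes for $y=0$. Thus
$$C(y,z)=Q_y(z)+L_y(z)+c(y),\tag{4.1}$$
where $Q_y$ is a quadratic form depending linearly on $y$, $L_y$ is a linear form depending quadratically on $y$, and $c$ is a cubic form.

**Proposition (4.2)** *Suppose that $C$ is irrational, and that $C(y,\cdot)$ is not the zero polynomial for any real $y\ne0$. Suppose also that one of the following holds.*

(a) *$k=9$, and $Q_y$ is non-degenerate for some $y$.*

(b) *$k=2$, $Q_y=0$ for all $y$, and $L_y(z)=q_1(y)z_1+q_2(y)z_2$ with $q_1,q_2$ linearly independent.*

*Then the values $C(y,z)$, with $y\in\mathbb Z^2$ primitive and $z\in\mathbb Z^k$, are dense in $\mathbb R$.*

For the rest of this section we assume that these values miss a bounded open interval $I$, and we fix $r\in I$. We are free to multiply $C$, $I$ and $r$ by a positive constant, and to change the basis of $\mathbb Z^2$. There are three cases.

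- *The linear case:* (b) holds.
- *The indefinite case:* (a) holds, and $Q_y$ is non-degenerate and indefinite on a non-empty open cone $\Omega$.
- *The definite case:* (a) holds, and $Q_y=\ell(y)Q$ with $Q$ positive definite and $\ell\neq0$ linear.

To see that these cases are exhaustive, assume (a). If some $Q_y$ is indefinite, we are in the indefinite case, since indefiniteness is an open condition and $\det Q_y$ is a non-zero polynomial. Otherwise some member $Q$ is positive definite. If another member $Q'$ were not proportional to $Q$, simultaneous diagonalization would give an indefinite member $Q'-aQ$.

In the definite case, for $\ell(y)>0$, we complete the square:
$$C(y,z)=\ell(y)\,Q(z+\xi(y))+m(y),\qquad m(y)=c(y)-\frac{Q^*(L_y)}{\ell(y)}.\tag{4.3}$$
Here $\xi(y)$ is a linear function of $L_y/\ell(y)$, and $Q^*$ is a positive definite quadratic form on the space of linear forms.

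**Lemma (4.4)** *In the definite case, there is a real $y_0\ne0$ with $\ell(y_0)=0$ such that $m(y+\tau y_0)\to-\infty$ as $\tau\to+\infty$, uniformly for bounded $y$ with $\ell(y)>0$.*

*Proof.* Take $y_0\neq0$ with $\ell(y_0)=0$. If $L_{y_0}\ne0$, then $Q^*(L_{y+\tau y_0})\gg\tau^4$ for large $\tau$, while $c(y+\tau y_0)\ll\tau^3$. If $L_{y_0}=0$, then $c(y_0)\ne0$, since $C(y_0,\cdot)\neq0$. Choose the sign of $y_0$ so that $c(y_0)<0$, and use $m\le c$. $\square$

**Lemma (4.5)** *After multiplying $C$ by a positive constant, $Q_y(z)+L_y(z)$ has integer coefficients.*

*Proof.* First consider the linear and indefinite cases. In the linear case put $\Omega=\mathbb R^2$. For each primitive $y\in\Omega$, the polynomial $Q_y+L_y$ in $z$ is a real multiple of a rational polynomial. This follows from Kronecker's theorem in the linear case, and from Corollary (3.7)(2), with constant sequences, in the indefinite case. By Lemma (1.1),
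$$Q_y(z)+L_y(z)=\lambda(y)G_0(y,z),\qquad G_0\in\mathbb Z[y,z].$$
The polynomial $\lambda$ divides $Q_y$ in the indefinite case, and divides both $q_1$ and $q_2$ in the linear case. So it is a form of degree $0$ or $1$. We are done unless it is an irrational linear form. Suppose it is, and choose primitive $y_j$ with $0\ne\lambda(y_j)\to0$.

In the linear case, $G_0=l_1(y)z_1+l_2(y)z_2$ with independent integral linear forms $l_1,l_2$. For primitive $y$, the greatest common divisor of $l_1(y),l_2(y)$ divides the determinant of $(l_1,l_2)$. So $C(y_j,\mathbb Z^2)$ comes within $O(|\lambda(y_j)|)$ of $r$.

In the indefinite case, the part of $G_0$ quadratic in $z$ is a fixed non-degenerate indefinite form $Q$. So $C(y_j,z)-r=\lambda(y_j)(Q(z+\xi_j)-R_j)$ for suitable $\xi_j,R_j$, and Corollary (3.7)(1) gives the same conclusion. In both cases we obtain a value in $I$, which is a contradiction.

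Now consider the definite case. Suppose $\ell$ is irrational. Alternate convergents of a continued fraction give primitive vectors $y_j=\tau_jy_0+o(1)$ with $\tau_j\to+\infty$ and $0<\ell(y_j)\to0$. By Lemma (4.4), $R_j=(r-m(y_j))/\ell(y_j)\to+\infty$. By (4.3) and Corollary (3.7)(1), $C(y_j,\mathbb Z^9)$ comes within $O(\ell(y_j))$ of $r$. This is again a contradiction.

So we can choose the basis of $\mathbb Z^2$, and scale $Q$ and $y_0$, so that $\ell=s$ and $y_0=(0,1)$. Fix an integer $s\ge1$ and put $y_j=(s,1+js)$. These vectors are primitive, and $R_j=(r-m(y_j))/s\to+\infty$. The distance from $R_j$ to $Q(\mathbb Z^9+\xi(y_j))$ has a positive lower bound. By Corollary (3.7)(2), $Q$ is a multiple of a rational form, and every limit point of $\xi(y_j)$ modulo $\mathbb Z^9$ is rational.

Each coordinate of $\xi(y_j)$ is a polynomial in $j$. By Theorem (1.6), its non-constant coefficients are rational. It is then periodic modulo $1$, so its constant coefficient is rational too. Thus $\xi(s,t)\in\mathbb Q^9$ for all integers $s\ge1$ and $t$. Scale $C$ so that $Q$ is rational. Then $L_y$ is rational at all these points, so its coefficients are rational. Clearing denominators finishes the proof. $\square$

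We keep this normalization. Call $y\in\mathbb C^2\setminus\{0\}$ *bad* if $\operatorname{rank}Q_y\le2$ in case (a), or if $L_y=0$ in case (b).

**Lemma (4.6)** *The basis of $\mathbb Z^2$ can be chosen so that the following hold.*

(1) *No point $(s,t)$ with $s\ne0$ is bad.*

(2) *In the indefinite case, for each $s>0$, $Q_{(s,t)}$ is non-degenerate and indefinite for all large positive $t$.*

(3) *In the definite case, $Q_{(s,t)}=sQ$, and for each $s>0$, $m(s,t)\to-\infty$ as $t\to+\infty$.*

*Proof.* In the definite case, use the basis from the previous proof. Consider the other two cases. Two non-proportional bad points would force $\operatorname{rank}Q_y\le4$ for all $y$ in case (a), and would force $q_1,q_2$ to be proportional in case (b). So there is at most one bad point in $\mathbb P^1(\mathbb C)$. If there is one, it is rational by Galois invariance, and we move it to $(0,1)$. This gives (1).

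It remains to arrange (2). If there is no bad point, choose the second basis vector in $\Omega$. Otherwise write $Q_y=sQ_1+tQ_2$, where $\operatorname{rank}Q_2\le2$. If $Q_2=0$, then (2) is clear, so suppose $Q_2\ne0$.

The kernel of $Q_2$ has dimension at least $7$, so a non-degenerate $Q_y$ cannot vanish on it. Choose $v$ in this kernel with $Q_1(v)\ne0$, and choose $u$ with $Q_2(u)\ne0$. Replacing $t$ by $-t$ if necessary, we may assume that these two numbers have opposite signs. Then $Q_y(u)Q_y(v)<0$ for fixed $s>0$ and large $t$. Also $\det Q_{(s,t)}$ is a non-zero polynomial in $t$. $\square$

Since $C$ is irrational, $c$ has an irrational coefficient. After multiplying by a positive integer, we can therefore write
$$C(y,z)=G(y,z)+c_1(y),$$
where $G$ is a cubic form with integer coefficients and one of the following holds.

(i) $c_1(1,t)-c_1(1,0)$ has an irrational coefficient.

(ii) $c_1(s,t)=\theta s^3$ with $\theta$ irrational.

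Put $s_0=1$ in case (i) and $s_0=-1$ in case (ii). We consider the equation
$$G(s,t,z)=N\tag{4.7}$$
in the unknown $z$, for integers $s,t,N$.

**Lemma (4.8)** *There are integers $t_0,N_0$ and a positive multiple $M$ of $6$ with the following property. If $(s,t,N)\equiv(s_0,t_0,N_0)\pmod M$, then (4.7) is soluble in $\mathbb Z_p^k$ for every prime $p\nmid s$.*

*Proof.* In case (a), consider the $3\times3$ minors of the integral matrix of $2Q_{(1,t)}$. In case (b), consider $q_1(1,t)$ and $q_2(1,t)$. By Lemma (4.6)(1), these polynomials have no common complex root. So the ideal they generate in $\mathbb Z[t]$ contains a positive integer $D$, which we take to be divisible by $6$.

Let $p\nmid Ds$. In case (b), $L_y\not\equiv0\pmod p$, so (4.7) is soluble in $\mathbb Z_p^2$. In case (a), $Q_y$ has rank at least $3$ modulo $p$. Restrict to a three dimensional subspace of $\mathbb F_p^9$ on which it is non-degenerate, and complete the square. A non-degenerate ternary form over $\mathbb F_p$ takes every value at some non-zero vector. So (4.7) has a non-singular solution modulo $p$, which lifts by Hensel's lemma.

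Next choose integral $t_0,z_0$ and an index $i$ such that $a=(\partial G/\partial z_i)(s_0,t_0,z_0)\ne0$. Put $N_0=G(s_0,t_0,z_0)$ and $M=Da^2$. Under the stated congruences, $G(s,t,z_0)\equiv N$ and $(\partial G/\partial z_i)(s,t,z_0)\equiv a$ modulo $M$. So Hensel's lemma gives a solution for each $p\mid D$. $\square$

*Proof of Proposition (4.2).* Fix an integer $s>0$. Suppose $t$ is sufficiently large, $N+c_1(s,t)\in I$, and (4.7) is soluble in $\mathbb Z_p^k$ for all $p$. Then (4.7) is soluble in $\mathbb Z^k$. This is elementary in the linear case. In the other cases it follows from Lemma (4.6) and Theorem (1.7). Note that in the definite case the quadratic part $sQ$ does not depend on $t$, and
$$\min_{z\in\mathbb R^9}\,(G(s,t,z)-N)=m(s,t)+O(1)\to-\infty.$$
An integer solution satisfies $C(s,t,z)\in I$.

So we get a contradiction once we find $s>0$ for which there are arbitrarily large $t$ prime to $s$, and integers $N$, such that $N+c_1(s,t)\in I$ and (4.7) is soluble in every $\mathbb Z_p^k$.

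In case (i), take $s=1$. By Theorem (1.6), $c_1(1,t_0+Mj)/M$ is uniformly distributed modulo $1$. So there are arbitrarily large $t\equiv t_0$, and integers $N\equiv N_0\pmod M$, with $N+c_1(1,t)\in I$. Lemma (4.8) gives solubility at all primes.

In case (ii), we take $s$ to be a prime $p\equiv-1\pmod M$. Since $G(0,t,z)=C(0,t,z)$ is not identically zero, there is an integer point $(t_1,z_1)$ with $t_1\ne0$ and $b=G(0,t_1,z_1)\ne0$.

Apply Theorem (1.6) to $\theta p^3/M$. For a positive proportion of the primes $p\equiv-1\pmod M$, there is $N\equiv N_0\pmod M$ with $N+\theta p^3\in I$. If $p\mid N$, then $\|\theta p^2\|\ll1/p$. By Theorem (1.6) again, this happens only for a set of primes of density zero. So we can fix such $p$ and $N$ with $p\nmid Nt_1b$.

We must solve (4.7) over $\mathbb Z_p$ with $s=p$. We have
$$G(p,ut_1,uz_1)-N\equiv bu^3-N\pmod p.$$
Since $p\equiv2\pmod3$, the right side has a simple non-zero root, and this lifts to a simple root $u\in\mathbb Z_p^\times$ of the left side. Thus the set
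$$\{(t,z)\in\mathbb Z_p^\times\times\mathbb Z_p^k\mid G(p,t,z)=N\}$$
has a non-singular point, and so it contains a $p$-adic manifold of dimension $k$.

By Lemma (4.6)(1), the algebraic set $\{(t,z)\mid\nabla_zG(p,t,z)=0\}$ has dimension at most $k-2$ in case (a), and is empty in case (b). Hence the manifold contains a point $(t_2,z_2)$ at which $\nabla_zG\ne0$. By Hensel's lemma, (4.7) with $s=p$ is soluble in $\mathbb Z_p^k$ for every $t$ which is $p$-adically close to $t_2$.

By the Chinese remainder theorem, there are arbitrarily large such integers $t$ with $t\equiv t_0\pmod M$. They are prime to $p$, and Lemma (4.8) gives solubility at all other primes. This completes the proof. $\square$

## §5 Rational subspaces

In this section $C$ is an irreducible cubic form of rank $n$ in $n\ge47$ variables, with $g(C)\le24$. We assume that its values at primitive integer points miss a bounded open interval $I$, and we fix $r\in I$.

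**Lemma (5.1)** *$C$ vanishes on a rational subspace of dimension $11$.*

*Proof.* Let $\epsilon>0$ be small. Since $20<2n-72$, Proposition (2.4) gives a symmetric convex body $\mathcal B$ on which $|C|\le\epsilon$ and which contains $11$ independent integer vectors. Let $W$ be their span. The lattice $W\cap\mathbb Z^n$ has a basis whose members are combinations of these vectors with coefficients in $[0,1]$. This basis lies in $11\mathcal B$, and we use it to identify the lattice with $\mathbb Z^{11}$.

Let $\delta$ be the largest absolute value of a coefficient of $C|_W$ in this basis. Then $\delta\ll\epsilon$. Here and below the implied constants depend at most on $r$.

Suppose $\delta>0$. A cubic form is determined by its values on $\{0,1,2,3\}^{11}$. So there is a primitive $u\in\mathbb Z^{11}$ with $|u|\le3$ and $|C(u)|\gg\delta$. Choose $u'$ with $|u'|\ll1$ such that $u,u'$ form part of a basis of $\mathbb Z^{11}$. Then all the vectors $ju+u'$, $j\in\mathbb Z$, are primitive in $\mathbb Z^n$.

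The cubic polynomial $h(j)=C(ju+u')$ has coefficients $O(\delta)$, and its leading coefficient is $\gg\delta$ in absolute value. So $r$ lies between $h(j)$ and $h(j+1)$ for some integer $j$ with $|j|\ll\delta^{-1/3}$. For this $j$,
$$|h(j)-r|\ll\delta(1+j^2)\ll\epsilon^{1/3}.$$
If $\epsilon$ is small enough, $h(j)\in I$, which is a contradiction. So $\delta=0$. $\square$

**Proposition (5.2)** *$C$ vanishes on a rational subspace $W_1$ with one of the following properties.*

(a) *$\dim W_1=9$, and $\Gamma(x,\cdot,\cdot)$ is non-degenerate on $W_1$ for some $x\in\mathbb R^n$.*

(b) *$\dim W_1=2$, and $\Gamma(\mathbb R^n,W_1,W_1)=0$.*

*Proof.* Let $W$ be as in Lemma (5.1). Choose coordinates $(y,z)\in\mathbb Z^{n-11}\times\mathbb Z^{11}$ on $\mathbb Z^n$ such that $W=\{y=0\}$, and write $C$ in the shape (4.1). Let $\varrho$ be the largest rank of $Q_y$ for real $y$. If $\varrho\ge9$, some $Q_y$ is non-degenerate on a non-empty open set of nine dimensional subspaces of $W$. A rational one among them satisfies (a). So assume $\varrho\le8$.

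Since $C$ has rank $n$, $\partial C/\partial z_1$ is not the zero polynomial. By Lemma (1.3), there is a real $y_0$ such that $C(y_0,\cdot)$ takes both signs. By continuity and homogeneity, for every large $y$ in a narrow open cone about $y_0$, the function $C(y,\cdot)$ is above $I$ on a ball of radius $\gg|y|$, and is below $I$ on another such ball.

Fix a large primitive $y$ in this cone with $\operatorname{rank}Q_y=\varrho$, and put $f=C(y,\cdot)$. Then $f(\mathbb Z^{11})$ misses $I$, and it contains points on both sides of $I$. Put
$$K=\{v\in W\mid\partial_vf=0\}=\operatorname{Ker}Q_y\cap\operatorname{Ker}L_y.$$
Then $\dim K\ge11-8-1=2$. We show that $K$ is rational.

Let $E$ be the closure of $\mathbb Z^{11}+K$. Since $f$ is invariant under translation by $K$, the set $f(E)$ misses $I$. The identity component $E^0$ of $E$ is a rational subspace containing $K$. Suppose $v\in E^0\setminus K$. For every $z\in\mathbb Z^{11}$, the function
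$$\tau\mapsto f(z+\tau v)=f(z)+\tau\,\partial_vf(z)+\tau^2Q_y(v)\qquad(\tau\in\mathbb R)$$
misses $I$.

- If $Q_y(v)>0$, choose $z$ with $f(z)$ below $I$.
- If $Q_y(v)<0$, choose $z$ with $f(z)$ above $I$.
- If $Q_y(v)=0$, choose $z$ with $\partial_vf(z)\ne0$. This is possible because $v\notin K$.

In each case the intermediate value theorem gives a contradiction. So $K=E^0$ is rational.

Finally let $y'$ be arbitrary. The form $Q_y+\tau Q_{y'}$ has rank at most $\varrho$, and for small $\tau$ it is non-degenerate on a fixed complement of $\operatorname{Ker}Q_y$. So its Schur complement on $\operatorname{Ker}Q_y$ vanishes. This Schur complement is $\tau Q_{y'}|_{\operatorname{Ker}Q_y}+O(\tau^2)$. Hence every $Q_{y'}$ vanishes on $\operatorname{Ker}Q_y\supset K$. Any rational plane $W_1\subset K$ now satisfies (b). $\square$

## §6 The Oppenheim conjecture for cubic forms

*Proof of Theorem (0.2).* Let $m\ge47$ be the rank of $C$. By Lemma (1.2), there are integer vectors $x_1,\dots,x_m$ which span a complement of the vertex of $C$, and for which $C(x_1),C(x_2)$ are linearly independent over $\mathbb Q$. The restriction of $C$ to their span $V$ is irrational, irreducible and of rank $m$. Primitive vectors of $V\cap\mathbb Z^n$ are primitive in $\mathbb Z^n$. So we may assume $m=n$.

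If $g(C)\ge25$, the theorem follows from Corollary (3.8). Suppose that $g(C)\le24$ and that the values at primitive points are not dense. Let $W_1$ be as in Proposition (5.2), and put $k=\dim W_1$. Choose coordinates $(y,z)\in\mathbb Z^{n-k}\times\mathbb Z^k$ with $W_1=\{y=0\}$, and write $C$ in the shape (4.1).

In case (5.2)(a), $\det Q_y$ is a non-zero polynomial. In case (5.2)(b), $Q_y=0$ and $L_y(z)=q_1(y)z_1+q_2(y)z_2$. The forms $q_i=\partial C/\partial z_i$ are then linearly independent, because $C$ has rank $n$.

Regard $C$ as a polynomial in $z$. It is irreducible and involves $z$, so its coefficients have no common factor in $\mathbb R[y]$, and hence none in $\mathbb C[y]$. Their common zero set $Z\subset\mathbb C^{n-k}$ is therefore a cone of codimension at least two.

Each of the following conditions holds for all pairs of integer points $(y,z),(y',z')$ outside a proper Zariski closed set. For the last one we use Lemma (1.2).

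(1) $y,y'$ are linearly independent, and their complex span meets $Z$ only at $0$.

(2) $\det Q_y\ne0$ in case (a), and $q_1(y)q_2(y')\ne q_1(y')q_2(y)$ in case (b).

(3) $C(y,z)$ and $C(y',z')$ are linearly independent over $\mathbb Q$.

Choose such a pair. Let $\Pi=\mathbb Ry+\mathbb Ry'$, and identify $\Pi\cap\mathbb Z^{n-k}$ with $\mathbb Z^2$. By (1), (2) and (3), the restriction of $C$ to $\Pi\times\mathbb R^k$ satisfies all the hypotheses of Proposition (4.2). So its values at the integer points with primitive first component are dense in $\mathbb R$. These points are primitive in $\mathbb Z^n$, which contradicts our assumption. $\square$

*Proof of Theorem (0.3).* If $C$ is a multiple of a rational form, it has a non-zero integer zero by Davenport's theorem [6]. If $C$ is irrational and $g(C)\ge25$, we apply Corollary (3.8). If $g(C)\le24$, then $2n-3g(C)\ge2$, and we apply Proposition (2.4) with $k=1$. $\square$
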